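\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjec}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\z}{\hat z}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Compactness and scalar curvature]{Compactness and differentiable stability\\ for three-manifolds\\ with scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
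\keywords{Scalar curvature, injectivity radius, conjugate radius, harmonic radius, compactness, stability, rigidity}

\begin{document}

\begin{abstract}
We show that in dimension three the compactness theorem of Anderson and Cheeger remains true when Ricci curvature is replaced by scalar curvature: lower bounds on the scalar curvature and the injectivity radius control the metric in $W^{1,q}$ for every $q<\infty$. Finiteness, stability and smoothing theorems follow, and with them an answer to the three-dimensional case of a question of Gromov. We also prove that a complete three-manifold with nonnegative scalar curvature and without conjugate points is flat. In higher dimensions the $W^{1,q}$ estimate holds under an additional Reifenberg condition.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Lower bounds on the Ricci curvature and on the injectivity radius together control a Riemannian metric. This was discovered in 1992:

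\begin{theorem}[Anderson--Cheeger \cite{AC}]\label{thm:AC}
For all $n\in\mathbb N$ and $\lambda,i_0,d>0$, the closed Riemannian $n$-manifolds with
\[
\Ric_M\geq-\lambda,\qquad \inj M\geq i_0,\qquad \diam M\leq d
\]
form a precompact set in the $C^\alpha$ topology, for every $\alpha<1$.
\end{theorem}

The proof rests on the Laplacian comparison theorem, which is not available under a bound on the \emph{scalar} curvature. The lack of a substitute is felt, for instance, in the work of Tuschmann and Wiemeler \cite{TW} on the stability of Green's inequality \cite{Green} between scalar curvature and conjugate radius. Their theorems carry hypotheses on the Ricci tensor, and they point to the absence of a convergence theory for scalar curvature as the obstacle. Even topological finiteness has been unclear. Gromov \cite[Section 1.1, Question (IV)]{Gromov} asks how complicated a closed manifold with $\scal\geq1$, $\inj\geq0.01$ and $\diam\leq1$ can be. He observes that every closed three-manifold has a metric satisfying the last two conditions.

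Existing regularity results for scalar curvature typically start from an almost extremal situation, such as almost Euclidean entropy \cite{LNN,Neumayer} or almost vanishing mass \cite{DS}, and give closeness in a sense weaker than $C^0$. The work which followed Green's theorem (see \cite{Gromov,Richard,GZ,GL}) bounds the injectivity or conjugate radius from above when the scalar curvature is uniformly positive. One is thus led to ask whether Theorem~\ref{thm:AC} itself holds for scalar curvature.

Our main result says that in dimension three it does, and that the underlying estimate is local. Let $D_r\subset\R^n$ be the open ball of radius $r$ about $0$, and let $\delta$ be the Euclidean metric. A \emph{harmonic chart of radius $r$ at $p$} is a smooth embedding $D_r\to M$ sending $0$ to $p$, whose inverse has harmonic components, and in which $g(0)=\delta$.

\begin{theorem}\label{thm:main}
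For all $3<q<\infty$ and $Q>0$ there is $r_0=r_0(q,Q)>0$ with the following property. Let $B_L(p)$ be a relatively compact ball in a Riemannian three-manifold, and suppose that
\[
\scal\geq-L^{-2}\quad\text{and}\quad\inj\geq L\qquad\text{on }B_L(p).
\]
Then there is a harmonic chart of radius $r=r_0L$ at $p$ in which
\[
\sup_{D_r}|g-\delta|+r^{1-3/q}\|\partial g\|_{L^q(D_r)}\leq Q .
\]
\end{theorem}

No bound on the volume, on the topology or on any other curvature is assumed. The first consequence contains an answer to Gromov's question in dimension three, even for a negative curvature bound.

\begin{cor}\label{cor:compact}
For $\lambda,i_0,d>0$ let $\mathcal S(\lambda,i_0,d)$ be the class of closed Riemannian three-manifolds with
\[
\scal_M\geq-\lambda,\qquad \inj M\geq i_0,\qquad \diam M\leq d .
\]
This class is precompact in the $C^\alpha$ topology for every $\alpha<1$. Its members have uniformly bounded volume and fall into finitely many diffeomorphism types.
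\end{cor}

The second consequence is a differentiable stability theorem.

\begin{cor}\label{cor:stable}
For all $\lambda,i_0,d,\eta>0$ there is $\epsilon>0$ such that any two manifolds in $\mathcal S(\lambda,i_0,d)$ at Gromov--Hausdorff distance less than $\epsilon$ are related by a $(1+\eta)$-bi-Lipschitz diffeomorphism.
\end{cor}

If only the conjugate radius is bounded below, the manifolds may collapse. The next theorem reduces this situation to collapse with bounded sectional curvature.

\begin{theorem}\label{thm:smooth}
For all $\lambda,i_0,\eta>0$ there is $K=K(\lambda,i_0,\eta)$ such that every complete three-manifold $(M,g)$ with $\scal_M\geq-\lambda$ and $\conj M\geq i_0$ carries a metric $g'$ with
\[
e^{-\eta}g\leq g'\leq e^{\eta}g,\qquad |{\sec_{g'}}|\leq K .
\]
Moreover, there is $\epsilon=\epsilon(\lambda,i_0)>0$ such that $M$ is diffeomorphic to an infranilmanifold if $\diam M\leq\epsilon$.
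\end{theorem}

The rigidity statement which corresponds to Theorem~\ref{thm:main} needs a hypothesis at one point only.

\begin{theorem}\label{thm:flat}
Let $M$ be a complete three-manifold with $\scal_M\geq0$. If there is a point $p\in M$ such that no geodesic through $p$ contains a pair of conjugate points, then $M$ is flat.
\end{theorem}

A paraboloid shows that it is not enough for $p$ to be a pole. Earlier flatness theorems for open manifolds without conjugate points assume an integrability condition on the Ricci curvature \cite{Guimaraes} or Euclidean asymptotics \cite{GMT}.

Only one step in the proof of Theorem~\ref{thm:main} depends on the dimension. We cannot carry out this step for $n\geq4$, but a purely metric hypothesis can replace it.

\begin{theorem}\label{thm:alln}
For each $n\geq2$ there is $\epsilon(n)>0$ such that Theorem~\ref{thm:main} holds in dimension $n$, with $n$ in place of $3$ and $r_0=r_0(n,q,Q)$, provided that in addition
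\begin{equation}\label{eq:reif}
d_{GH}\big((B_s(x),x),(D_s,0)\big)\leq\epsilon(n)\,s\qquad\text{for all }x\in B_{L/2}(p),\ 0<s\leq L/2 .
\end{equation}
\end{theorem}

\begin{remark}
The range $\alpha<1$ in Corollary~\ref{cor:compact} is optimal. Let $\kappa\geq0$ be a bump function of integral one, and let $u_t$ be the solution with mean zero of $-\Delta u_t=t^{-1}\kappa(x/t)-t$ on $\R^2/\mathbb Z^2$. Then $|u_t|+|du_t|$ stays bounded as $t\to0$. The metrics $e^{2u_t}\delta$ have curvature bounded below and no short geodesic loops, and the positive part of the curvature has bounded integral along short geodesics. So their injectivity radii are bounded below. The holonomy around the bump is a rotation by an angle comparable to $t$, whereas in a $C^1$ convergent sequence loops of length $O(t)$ have holonomy $\mathrm{id}+o(t)$. Hence the products with a circle are not $C^1$ precompact.
\end{remark}

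The proof of Theorem~\ref{thm:main} follows the blow-up scheme of Anderson \cite{Anderson} and Anderson--Cheeger \cite{AC}. In this scheme one has to show that the blow-up limit is flat and that the convergence is strong. Both points need new arguments here.

For flatness we study the constant term $a$ of Green's function $G=1/r+a+\dots$. Thomson's principle, applied to the flow along the geodesics from the pole, shows that the absence of conjugate points forces $a\leq0$. Nonnegative scalar curvature pushes $a$ the other way. For this second fact we use a local form of the monotonicity formula of Munteanu and Wang \cite{MW}, which is based on the level set identity of Stern \cite{Stern}; see also \cite{Colding,AMO}. Under nonnegative Ricci curvature the constant $a$ has been used as a measure of non-flatness in \cite{HLZ}.

For strong convergence we show that the absence of conjugate points gives one-sided pointwise bounds on a family of singular integrals of order one of the metric. The scalar curvature bounds one of them from the other side, and this suffices to bound them all. Together with the harmonic gauge condition they form an elliptic system, for the same reason that the X-ray transform is elliptic on solenoidal tensors \cite{Sharafutdinov}.

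Section~\ref{sec:prelim} collects the known results we use and proves three lemmas on Jacobi fields and Green's functions. Theorems~\ref{thm:main} and~\ref{thm:alln} are proved in Section~\ref{sec:proof}, and the remaining statements in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\noindent Manifolds are connected, and metrics other than limit metrics are smooth. The inequality $\inj(x)\geq L$ means that $\exp_x$ is defined on the open ball of radius $L$ and embeds it. A pointed $n$-manifold $(M,p)$ is called \emph{$L$-controlled} if $B_L(p)$ is relatively compact and $\scal\geq-L^{-2}$, $\inj\geq L$ on $B_L(p)$.

The \emph{harmonic radius} $r_h(x)$ is the supremum of the radii $r$ of harmonic charts at $x$ with
\[
r^{2/3}[g]_{C^{2/3}(D_r)}\leq 1/100 .
\]
It has a positive lower bound on each compact set. All that matters about the exponent $2/3$ is that it exceeds $1/2$.

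We use the convergence theorem of Cheeger and Gromov in the following form.

\begin{theorem}[{see \cite[Chapter 10]{Petersen}}]\label{thm:CG}
Let $0<\alpha<\gamma<1$ and $L_i\to\infty$, and let $B_{L_i}(p_i)\subset M_i^n$ be relatively compact balls. Suppose that each of their points is the centre of a chart of fixed radius in which $|g_i-\delta|\leq1/2$ and $\|g_i\|_{C^\gamma}$ is bounded by a fixed constant. Then a subsequence of $(M_i,p_i)$ converges in the pointed $C^\alpha$ topology to a complete manifold with a $C^\alpha$ metric.
\end{theorem}

A distance preserving bijection between manifolds with $C^\alpha$ metrics is a $C^{1,\alpha}$ diffeomorphism which preserves the metric tensors \cite{Taylor}. We also need Croke's isoperimetric inequality.

\begin{theorem}[{\cite[Theorem 11]{Croke}}]\label{thm:croke}
Let $\Omega$ be a compact Riemannian three-manifold with boundary in which every geodesic reaches the boundary and minimizes until it does. Then $\vol(\Omega)^2\leq C\area(\partial\Omega)^3$ with an absolute constant $C$.
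\end{theorem}

For a unit vector $v\in T_pM$ put $\gamma_v(t)=\exp_p(tv)$. Let $A=A_v(t)$ be the normal Jacobi tensor along $\gamma_v$ with $A(0)=0$ and $A'(0)=I$, written in a parallel frame. With $J=\det A$ we have $\dvol=J\,dr\,dv$ in polar coordinates. Before the first conjugate point,
\begin{equation}\label{eq:amgm}
J^{-2/(n-1)}\leq\tfrac1{n-1}\tr(A^TA)^{-1},
\end{equation}
with equality only if $A^TA$ is a multiple of $I$. The following lemma uses the classical formula for a second Jacobi tensor, familiar from the Berger--Kazdan inequality \cite[Appendices D and E]{Besse}.

\begin{lemma}\label{lem:jacobi}
Suppose that $\gamma_v|_{[-R,R]}$ contains no pair of conjugate points, and put
\[
I_R(v)=\lim_{\epsilon\to0}\Big(\frac1{n-1}\int_\epsilon^R\tr(A_v^TA_v)^{-1}\,dt-\frac1\epsilon\Big).
\]
Then $I_R(v)+I_R(-v)\leq0$.
\end{lemma}

\begin{proof}
Since $A=tI+O(t^3)$, we have $\int_t^R(A^TA)^{-1}=t^{-1}I+P_v+O(t)$ for a matrix $P_v$ of trace $(n-1)I_R(v)$. As $A^TA'$ is symmetric,
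\[
Y_v(t)=A(t)\int_t^R(A^TA)^{-1}=I+tP_v+O(t^2)
\]
is a Jacobi tensor, and $Y_v(R)=0$. For $e\perp v$, the fields $Y_ve$ and $Y_{-v}e$ join to a continuous field along $\gamma_v|_{[-R,R]}$ which vanishes at both ends. Its index form is $-\langle(P_v+P_{-v})e,e\rangle$, and this is nonnegative. Now take the trace.
\end{proof}

For the rest of this section $n=3$. Let $B$ be a compact Riemannian manifold diffeomorphic to a closed ball, $p$ an interior point and $r=d(p,\cdot)$. Let $G$ be the solution of $\Delta G=-4\pi\delta_p$ with $G|_{\partial B}=0$, and put $w=|\nabla G|$. The standard parametrix gives a number $a$ with
\begin{equation}\label{eq:expansion}
G=\frac1r+a+O(r),\qquad\nabla G=\nabla\frac1r+O(1).
\end{equation}
The integral of $w$ over each regular level set of $G$ is $4\pi$.

\begin{lemma}\label{lem:thomson}
Suppose that $B$ is the diffeomorphic image under $\exp_p$ of the closed ball of radius $R$, and that no $\gamma_v|_{[-R,R]}$ contains a pair of conjugate points. Then
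\[
4\pi a+\int_B\Big|\nabla G+\frac{\nabla r}J\Big|^2\dvol+\int_{S^2}\int_0^R\Big(\frac12\tr(A^TA)^{-1}-\frac1J\Big)\,dr\,dv\leq0 .
\]
In particular, $a\leq0$.
\end{lemma}

\begin{proof}
Put $V=\nabla r/J$. By \eqref{eq:expansion}, the integrals over $\{r>\epsilon\}$ satisfy
\begin{gather*}
\int|\nabla G|^2=4\pi\Big(\frac1\epsilon+a\Big)+O(\epsilon),\qquad\int|V|^2=\int_{S^2}\int_\epsilon^R\frac{dr\,dv}J,\\
\int\langle\nabla G,V\rangle=\int_{S^2}\int_\epsilon^R\partial_rG\,dr\,dv=-4\pi\Big(\frac1\epsilon+a\Big)+O(\epsilon).
\end{gather*}
Hence the left-hand side in the lemma equals $\int_{S^2}I_R(v)\,dv$, which is nonpositive by Lemma~\ref{lem:jacobi}. The last claim follows from \eqref{eq:amgm}.
\end{proof}

The scalar curvature bounds $a$ from the other side. The computation is a variant of the one in \cite{MW}.

\begin{lemma}\label{lem:level}
Let $t_0>0$ be a regular value of $G$, and let $\sigma\geq0$. Put $u=G+\sigma$, $\tau=t_0+\sigma$ and
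\[
H=\nabla^2u-\frac{3\,du\otimes du-w^2g}{u}.
\]
Then, with $|H|^2/w$ read as zero where $w=0$,
\[
\frac12\int_{\{u>\tau\}}\Big(1-\frac{\tau^2}{u^2}\Big)\Big(\frac{|H|^2}w+w\scal\Big)\dvol\leq\frac2\tau\int_{\{G=t_0\}}w^2+16\pi(a+\sigma).
\]
\end{lemma}

\begin{proof}
For $t>\sigma$ the sets $\{u>t\}\cup\{p\}$ and $\{u<t\}$ are connected, by the maximum principle. Since $H_1(B)=0$, every regular level set is connected. Its Gauss curvature $K$ therefore has integral at most $4\pi$. Where $w>0$, the Bochner formula and the Gauss equation give Stern's identity
\[
\Delta w=\frac{|\nabla^2u|^2}{2w}+\Big(\frac{\scal}2-K\Big)w,
\]
and expanding $|H|^2$ gives
\[
\frac{|\nabla^2u|^2}{2w}=\frac{|H|^2}{2w}+\frac{3\langle\nabla w,\nabla u\rangle}u-\frac{3w^3}{u^2}.
\]
The Bochner formula also gives $\Delta\sqrt{w^2+\epsilon}\geq-|\Ric|\,w$ on all of $B\setminus\{p\}$. So for $0\leq\psi\in C_c^\infty(\sigma,\infty)$, Fatou's lemma yields
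\[
\int w\,\Delta(\psi(u))\geq\int_{\{w>0\}}\psi(u)\,\Delta w .
\]
Put $W(t)=\int_{\{u=t\}}w^2$. We insert the two identities, integrate the term with $\nabla w$ by parts, and use the coarea formula and Sard's theorem. The result is
\[
\frac12\int\psi(u)\Big(\frac{|H|^2}w+w\scal\Big)\leq\int\Big(\psi''+\frac{3\psi'}t\Big)W\,dt+4\pi\int\psi\,dt
=\int\Big(\psi''+\frac{3\psi'}t\Big)(W-4\pi t^2)\,dt .
\]
As $W$ is continuous near $\tau$, mollification allows us to take
\[
\psi(t)=(1-\tau^2/t^2)_+\,\zeta(t/T),
\]
where $\zeta$ is a nonincreasing cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t<T$, the distribution $\psi''+3\psi'/t$ is the point mass of weight $2/\tau$ at $\tau$. It contributes at most $2W(\tau)/\tau$. By \eqref{eq:expansion}, $W(t)-4\pi t^2=-8\pi(a+\sigma)t+O(1)$ as $t\to\infty$. Since $\int(t\zeta''+3\zeta')\,dt=-2$, the contribution of $[T,2T]$ tends to $16\pi(a+\sigma)$ as $T\to\infty$.
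\end{proof}

\section{Proof of the main result}\label{sec:proof}

\noindent We first identify the blow-up limits. This is the only step which needs $n=3$.

\begin{prop}\label{prop:limit}
Let $(M_i,p_i)$ be $L_i$-controlled three-manifolds with $L_i\to\infty$ and $r_h>1$ on $B_{L_i}(p_i)$. If they converge in the pointed $C^{2/3}$ topology to a complete manifold $M_\infty$, then $M_\infty$ is isometric to $\R^3$.
\end{prop}

\begin{proof}
Fix $x\in M_\infty$ and points $x_i\in M_i$ converging to $x$. For large $i$ let $R=L_i/4$, and let $G=G_i$ be Green's function of the closed ball of radius $R$ about $x_i$, with pole $x_i$. Lemma~\ref{lem:thomson} applies, so $a\leq0$. Below, $C$ denotes absolute constants.

\emph{Step 1: bounds on $G$.} Let $\nu(t)=\vol\{G>t\}$. At regular values, Theorem~\ref{thm:croke} and the Cauchy--Schwarz inequality give
\[
\nu(t)^{4/3}\leq C\area\{G=t\}^2\leq C\int_{\{G=t\}}w\int_{\{G=t\}}\frac1w=-4\pi C\,\nu'(t).
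\]
As $\nu$ is monotone, it follows that
\begin{equation}\label{eq:weak}
\nu(t)\leq Ct^{-3}.
\end{equation}
Put $m=\min(r,1)$, and let $0<r(y)\leq R-1$. We apply the Harnack inequality and the Schauder estimates in the harmonic chart at $y$. They show that $G$ is comparable to $G(y)$ on $B_{m(y)/4}(y)$, and that $w(y)\leq CG(y)/m(y)$. This ball has volume at least $m(y)^3/C$, so \eqref{eq:weak} gives $G\leq C/m$. The flux of $-\nabla G$ through each coordinate sphere about $x_i$ is $4\pi$, so the same estimates give $G\geq1/(Cr)$ for $r\leq1/2$. In particular,
\begin{equation}\label{eq:grad}
w\leq C(G+G^2)\qquad\text{on }\{0<r\leq R-1\}.
\end{equation}

\emph{Step 2: the tensor $H$ is small.} Choose a regular value $t_0\in[L_i^{-1/4},2L_i^{-1/4}]$. Suppose that the connected set $\{G>t_0/2\}\cup\{x_i\}$ reaches $\{r=R-1\}$. Then it contains points at each of the distances $1,2,\dots,\lfloor R-1\rfloor$ from $x_i$, and Step 1 gives
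\[
L_i/C\leq\nu(t_0/C)\leq CL_i^{3/4}.
\]
This is false for large $i$. So \eqref{eq:grad} holds on $\{G\geq t_0\}$, and with \eqref{eq:weak} we obtain
\[
\int_{\{G=t_0\}}w^2\leq Ct_0,\qquad\int_{\{G>t_0\}}w\leq Ct_0^{-2}.
\]
Apply Lemma~\ref{lem:level} with $\tau=\sqrt{t_0}$ and $\sigma=\tau-t_0$. For $u_i=G_i+\sigma$ it gives
\begin{equation}\label{eq:Hsmall}
\int_{\{u_i>2\tau\}}\frac{|H_i|^2}{w_i}\leq C\sqrt{t_0}+CL_i^{-2}t_0^{-2}\longrightarrow0 .
\end{equation}

\emph{Step 3: the limit function.} By Step 1 and the Schauder estimates for equations in divergence form, a subsequence of $u_i$ converges in $C^1_{\rm loc}(M_\infty\setminus\{x\})$ to a positive function $u$, which tends to infinity at $x$. Since $H_i=0$ almost everywhere on $\{w_i=0\}$, \eqref{eq:Hsmall} shows that $H_i\to0$ in $L^2_{\rm loc}$ away from $x$. By the definition of $H_i$,
\[
\Big|\nabla\frac{w_i}{u_i^2}\Big|\leq\frac{|H_i|}{u_i^2}\quad\text{a.e.},\qquad
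\nabla^2\frac1{2u_i^2}=\frac{w_i^2}{u_i^4}\,g_i-\frac{H_i}{u_i^3}.
\]
The first relation shows that $|\nabla u|/u^2$ is a constant $\kappa$, which is positive because $u$ is not constant. Thus $1/(\kappa u)$ is a positive $C^1$ function with unit gradient on $M_\infty\setminus\{x\}$, and it tends to zero at $x$. Being $1$-Lipschitz, it is at most $d(x,\cdot)$. By completeness, a maximal descending gradient curve must end at $x$, which gives the opposite inequality. Hence $1/(\kappa u)=d(x,\cdot)$.

So $f_x=\frac12d(x,\cdot)^2$ is of class $C^1$ on $M_\infty$. Away from $x$ it is the $C^1_{\rm loc}$ limit of $f_{x,i}=\frac12(\kappa u_i)^{-2}$, and the second relation shows that $\nabla^2f_{x,i}-g_i\to0$ in $L^2_{\rm loc}$ there.

\emph{Step 4: linear functions.} Let $\mathcal V$ be the span of all functions $f_x-f_y$ with $x,y\in M_\infty$. Given $\ell,\ell'\in\mathcal V$, apply Step 3 to the finitely many poles involved, along a common subsequence. Away from these poles, $\ell$ and $\ell'$ are $C^1_{\rm loc}$ limits of functions whose Hessians tend to zero in $L^2_{\rm loc}$. Therefore $\langle d\ell,d\ell'\rangle$ is constant on $M_\infty$.

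It follows that $\mathcal V$ is spanned modulo constants by $k\leq3$ functions $\ell_1,\dots,\ell_k$ whose differentials are orthonormal at every point. The map $(\ell_1,\dots,\ell_k):M_\infty\to\R^k$ is injective, because $f_x-f_y$ separates $x$ from $y$. So $k=3$ by invariance of domain. The map is then an injective local isometry defined on a complete manifold, hence an isometry onto $\R^3$.
\end{proof}

We turn to the gain of regularity, which holds in every dimension $n\geq2$. Let $\omega$ be a smooth even function on $S=S^{n-1}$, with spherical gradient $\nabla\omega$ and spherical Laplacian $\Delta_S\omega$. For $v\in S$ and a symmetric matrix $b$ put
\begin{equation}\label{eq:K}
\begin{split}
K_\omega(v;b)&=\tfrac12\big((n+1)\omega-\Delta_S\omega\big)\,b(v,v)-\omega\tr b-2b(v,\nabla\omega)\\
&=-\tfrac12(\Delta_S+n-1)\big(\omega(v)\,b(v,v)\big).
\end{split}
\end{equation}
The two expressions agree because $\Delta_S(b(v,v))=2\tr b-2n\,b(v,v)$. For $z\in\R^n\setminus\{0\}$ we write $s=|z|$ and $\z=z/s$. For a function $F$ on $D_1\setminus\{0\}$ we write
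\[
[F]=\lim_{\epsilon\to0}\int_{\{\epsilon<s<1\}}F(z)\,s^{-n-1}\,dz .
\]

\begin{lemma}\label{lem:point}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $g=\delta+h$ be a smooth metric on $D_3$ for which the coordinate functions are harmonic. Suppose that
\[
|h(z)|\leq\eta_0|z|^{2/3},\qquad\scal\geq-1,\qquad\inj(0)>2,
\]
and that no geodesic $\gamma_v|_{[-2,2]}$ with $\gamma_v(0)=0$ contains a pair of conjugate points. Then for every smooth even $\omega$,
\[
\big|[K_\omega(\z;h(z))]\big|\leq C(n,\omega).
\]
\end{lemma}

\begin{proof}
Write $\mathcal L_\omega=[K_\omega(\z;h)]$. The constants $C$ and those implied by $O(\cdot)$ depend only on $n$ and $\omega$, while those implied by $O_g(\cdot)$ may also depend on $g$. Since $2/3>1/2$, we have $[|h|^2+s^2]\leq C$.

Let $r$ be the $g$-distance from $0$, and let $\theta(z)\in S$ be the initial direction of the minimizing geodesic from $0$ to $z$. For small $\eta_0$ we have $3/4\leq r/s\leq5/4$. Put
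\[
\mu=\sqrt{\det g},\qquad\rho=r-s,\qquad c=\langle dr,ds\rangle_g,\qquad y=sJ^{-1/(n-1)}.
\]
Thus $c$ is the derivative of $s$ along the radial geodesics, and
\begin{equation}\label{eq:measure}
y^{n-1}\mu\,s^{-n-1}\,dz=s^{-2}\,dr\,dv .
\end{equation}

The limits at $0$ are handled by parity. Since $g$ is smooth, Taylor expansion shows that $h$, $y-1$, $c-1$, $\rho/s$ and $\omega(\theta)-\omega(\z)$ all have the form
\begin{equation}\label{eq:odd}
s\cdot(\text{an odd function of }\z)+O_g(s^2),
\end{equation}
and that $|d\rho|+|\theta-\z|=O_g(s)$. Every function to which we apply the bracket has the form \eqref{eq:odd}, so all brackets exist. Moreover, for small $\epsilon$ the geodesic $\gamma_v|_{[0,2]}$ meets $\{s=\epsilon\}$ at exactly one time $r_\epsilon(v)$, and
\begin{equation}\label{eq:parity}
\int_S\omega(v)\Big(\frac1{r_\epsilon}-\frac1\epsilon\Big)dv=O_g(\epsilon),\qquad
\int_S\big(\omega(\z(\gamma_v(r_\epsilon)))-\omega(v)\big)\,dv=O_g(\epsilon^2),
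\end{equation}
because the leading terms of both integrands are odd in $v$.

\emph{Step 1: the scalar curvature gives $\mathcal L_1\geq-C$.} In this step all differential operators are Euclidean. Let $f=\log\mu$. In harmonic coordinates $\partial_i(\mu g^{ik})=0$, and
\[
\scal=-\partial_i(g^{ik}\partial_kf)-|df|_g^2+g^{im}\Gamma_{il}^k\Gamma_{mk}^l .
\]
The last term equals $-\frac14|\partial h|^2+\frac12\partial_lh_{ik}\partial_kh_{il}+O(|h||\partial h|^2)$, and
\[
\partial_lh_{ik}\partial_kh_{il}=|\dv h|^2+\partial_l\big(h_{ik}\partial_kh_{il}-h_{il}\partial_kh_{ik}\big).
\]
Both $\dv h$ and $\frac12d\tr h$ equal $df+O(|h||\partial h|)$. For small $\eta_0$ we conclude that
\[
-1\leq\scal\leq-\tfrac12\Delta\tr h+\dv Z-\tfrac18|\partial h|^2,\qquad|Z|\leq C|h||\partial h| .
\]
Multiply by $\psi=\chi(s)^2s^{1-n}$, where $\chi$ is a cutoff function equal to $1$ on $[0,1/2]$ and to $0$ near $1$, and integrate by parts over $\{\epsilon<s<1\}$. The boundary terms at $s=\epsilon$ tend to zero by parity. We have $\Delta s^{1-n}=(n-1)s^{-n-1}$ and
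\[
|Z||d\psi|\leq\tfrac18|\partial h|^2\psi+C|h|^2s^{-n-1}.
\]
It follows that $[\tr h]\leq C$.

The tensor $\mu g^{-1}-\delta=\frac12(\tr h)\delta-h+O(|h|^2)$ is divergence free. We integrate it against the derivative $s^{-n-1}(\delta-(n+1)\z\otimes\z)$ of the vector field $s^{-n-1}z$. The boundary term at $s=\epsilon$ again tends to zero by parity, and we find
\[
(n+1)[h(\z,\z)]=\tfrac32[\tr h]+O(1).
\]
Therefore
\begin{equation}\label{eq:L1}
\mathcal L_1=\tfrac{n+1}2[h(\z,\z)]-[\tr h]=-\tfrac14[\tr h]+O(1)\geq-C .
\end{equation}

\emph{Step 2: integration along the radial geodesics.} Let $\varphi=(1/s-1)_+$. This function vanishes at $r=2$, and its derivative along $\gamma_v$ is $-cs^{-2}$ where $s<1$. Put $X=y^{n-1}(y^2-c)\mu$. By \eqref{eq:measure},
\[
X\,s^{-n-1}\,dz=\big(J^{-2/(n-1)}-cs^{-2}\big)\,dr\,dv .
\]
If $\omega\geq0$, then \eqref{eq:amgm}, \eqref{eq:parity} and Lemma~\ref{lem:jacobi} give
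\begin{equation}\label{eq:line}
[\omega(\theta)X]\leq\lim_{\epsilon\to0}\int_S\omega(v)\Big(\frac1{r_\epsilon}+I_2(v)-\frac1\epsilon+1\Big)dv\leq\int_S\omega .
\end{equation}
From now on $\omega$, $\nabla\omega$ and $\Delta_S\omega$ are evaluated at $\z$ unless an argument is shown. Integrate the derivative of $\varphi\,\omega(\z)$ along $\gamma_v$ from $r_\epsilon$ to $2$, and then integrate over $v$. With \eqref{eq:measure} and \eqref{eq:parity} this gives
\begin{equation}\label{eq:flux}
\big[\omega\cdot(y^{n-1}c\mu-1)\big]=\big[(1-s)\,y^{n-1}\mu\;s\langle dr,d(\omega(\z))\rangle_g\big].
\end{equation}

\emph{Step 3: the quadratic terms are bounded.} Put
\[
E=(n-1)y^{n+1}-(n+1)y^{n-1}+2 .
\]
For $y>0$ this is comparable to $(y-1)^2(1+y)^{n-1}$. Hence
\begin{equation}\label{eq:E}
|y^k-1|\leq C(\sqrt E+E)\quad(0\leq k\leq n+1),\qquad1\leq C(y^{n-1}+E).
\end{equation}
We have the identities
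\begin{align*}
(n-1)y^{n-1}(y^2-c)&=E+(n+1)y^{n-1}(1-c)+2(y^{n-1}c-1),\\
2(1-c)&=|d\rho|_g^2+1-|ds|_g^2=|d\rho|_g^2+h(\z,\z)+O(|h|^2).
\end{align*}
Since $\mu=1+\frac12\tr h+O(|h|^2)$, they combine to
\begin{equation}\label{eq:X}
\begin{split}
(n-1)X={}&\big(E+\tfrac{n+1}2y^{n-1}|d\rho|_g^2\big)\mu+\tfrac{n+1}2h(\z,\z)-\tr h\\
&+2(y^{n-1}c\mu-1)+O\big(|h|^2+|h|(\sqrt E+E)\big).
\end{split}
\end{equation}
Take the bracket of \eqref{eq:X}. Use \eqref{eq:line} and \eqref{eq:flux} with $\omega=1$, together with \eqref{eq:L1}. Since $[E]$ is finite, the error term can be absorbed when $\eta_0$ is small, and we obtain
\[
[E]+[y^{n-1}|d\rho|^2]\leq C .
\]
Along $\gamma_v$ the function $\z$ starts at $v=\theta$, and its derivative is $O((|d\rho|+|h|)/s)$. By Hardy's inequality,
\[
\int_0^{1/2}|\z-\theta|^2\,\frac{dr}{r^2}\leq C\int_0^{1/2}\big(|d\rho|^2+|h|^2\big)\frac{dr}{r^2}.
\]
Integrating over $v$ and using \eqref{eq:measure} and \eqref{eq:E}, we get $[y^{n-1}|\theta-\z|^2]\leq C$; the region $r\geq1/2$ contributes a bounded amount. Now put
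\[
\beta=|d\rho|+|\theta-\z|+|h|+s,\qquad\mathcal Q=\beta^2+E .
\]
The function $\beta$ is bounded, so the last estimates and \eqref{eq:E} give
\begin{equation}\label{eq:Q}
[\mathcal Q]\leq C,\qquad\beta\,|y^k-1|+\beta^2y^k\leq C\mathcal Q\quad(0\leq k\leq n+1).
\end{equation}

\emph{Step 4: the linear terms.} Let $\omega\geq0$. Since $1-c=O(\beta)$, \eqref{eq:Q} shows that $|\theta-\z||X|\leq C\mathcal Q$. So \eqref{eq:line} implies $[\omega X]\leq C$. Moreover,
\[
s\langle dr,d(\omega(\z))\rangle_g=d\rho(\nabla\omega)-h(\z,\nabla\omega)+O(\beta^2).
\]
This is $O(\beta)$, so by \eqref{eq:Q} the factor $(1-s)y^{n-1}\mu$ in \eqref{eq:flux} may be replaced by $1$ at a bounded cost. Multiplying \eqref{eq:X} by $\omega$ and taking the bracket, we obtain
\begin{equation}\label{eq:almost}
\big[\tfrac{n+1}2\omega\,h(\z,\z)-\omega\tr h-2h(\z,\nabla\omega)\big]+2[d\rho(\nabla\omega)]\leq C .
\end{equation}
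To evaluate the last term, put $m(s)=\int_S\rho(sv)\,\Delta_S\omega(v)\,dv$. Then $m(1)=O(1)$, and $m(s)=O_g(s^3)$ by parity. Integration by parts, first on $S$ and then in $s$, gives
\[
[d\rho(\nabla\omega)]=-\int_0^1\frac{m(s)}{s^3}\,ds=-\tfrac12[\Delta_S\omega\cdot\partial_s\rho]+O(1).
\]
The equation $|dr|_g=1$ gives $\partial_s\rho=\frac12h(\z,\z)+O(\beta^2)$. Hence \eqref{eq:almost} says precisely that
\[
\mathcal L_\omega\leq C\qquad\text{for }\omega\geq0 .
\]
For an arbitrary even $\omega$, apply this to $\|\omega\|_\infty\pm\omega$. By linearity and \eqref{eq:L1} we get $\pm\mathcal L_\omega\leq C-\|\omega\|_\infty\mathcal L_1\leq C$.
\end{proof}

Applying the lemma at every point of a chart leads to an elliptic system.

\begin{prop}\label{prop:reg}
For $n\geq2$ and $1<q<\infty$ there are $\eta,C>0$, depending only on $n$ and $q$, with the following property. Suppose that a harmonic chart of radius $10$ in a Riemannian $n$-manifold satisfies $[g]_{C^{2/3}(D_{10})}\leq\eta$, and that $\scal\geq-1$ and $\inj\geq10$ on its image. Then $\|\partial g\|_{L^q(D_{1/2})}\leq C$.
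\end{prop}

\begin{proof}
Fix $\chi\in C_c^\infty(D_1)$ with $\chi=1$ on $D_{1/2}$, and put $k=\chi\cdot(g-\delta)$. Let $\omega$ run through the finitely many functions $v_lv_m$. For a symmetric matrix $\Lambda$ near $I$ define
\[
T_{\omega,\Lambda}k(x)=\mathrm{p.v.}\int_{\R^n}K_\omega\big(\z;\Lambda(k(x+\Lambda z)-k(x))\Lambda\big)\,|z|^{-n-1}\,dz .
\]
Put $\Lambda(x)=g(x)^{-1/2}$ on $D_2$ and $\Lambda(x)=I$ elsewhere, so that $|\Lambda(x)-I|\leq C\eta$.

Let $x\in D_2$ and $\Lambda=\Lambda(x)$. The pull-back of $g$ under $z\mapsto x+\Lambda z$ is $\delta+h$ with $h(z)=\Lambda(g(x+\Lambda z)-g(x))\Lambda$. For small $\eta$ it satisfies the hypotheses of Lemma~\ref{lem:point}. For $|z|\leq1$ we have
\[
k(x+\Lambda z)-k(x)=\chi(x)\big(g(x+\Lambda z)-g(x)\big)+d\chi_x(\Lambda z)\,(g(x)-\delta)+O(|z|^{5/3}).
\]
The middle term is odd in $z$ and $K_\omega$ is even, so this term does not contribute. Thus the lemma gives $|T_{\omega,\Lambda(x)}k(x)|\leq C$ on $D_2$. Outside $D_2$ the same quantity is at most $C|x|^{-n-1}$. Hence
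\begin{equation}\label{eq:Tbound}
\|T_{\omega,\Lambda(\cdot)}k(\cdot)\|_{L^q(\R^n)}\leq C .
\end{equation}

For fixed $\Lambda$ the operator $T_{\omega,\Lambda}$ is a Fourier multiplier. We have
\[
\int_0^\infty(1-\cos ts)\,s^{-2}\,ds=\frac\pi2|t|,
\]
and $(\Delta_S+n-1)|\xi\cdot v|$ is $2|\xi|$ times the surface measure of the equator $S\cap\xi^\perp$. By \eqref{eq:K}, the symbol of $T_{\omega,\Lambda}$ at $\xi$ therefore sends a symmetric matrix $b$ to
\[
-\frac\pi2\int_SK_\omega(v;\Lambda b\Lambda)\,|\Lambda\xi\cdot v|\,dv=\frac\pi2\,|\Lambda\xi|\int_{S\cap(\Lambda\xi)^\perp}\omega(v)\,b(\Lambda v,\Lambda v)\,dv .
\]
This is homogeneous of degree one in $\xi$, and smooth in $(\Lambda,\xi)$ for $\xi\neq0$. By Mikhlin's multiplier theorem, $\|\partial_\Lambda^mT_{\omega,\Lambda}k\|_{L^q}\leq C_m\|\partial k\|_{L^q}$ for every $m$, uniformly for $\Lambda$ in a fixed ball about $I$. The Sobolev embedding theorem in the variable $\Lambda$ then gives
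\[
\big\|\sup\nolimits_\Lambda|\partial_\Lambda T_{\omega,\Lambda}k|\big\|_{L^q}\leq C\|\partial k\|_{L^q}.
\]
With \eqref{eq:Tbound} we obtain the first of the two inequalities
\begin{equation}\label{eq:system}
\|T_{\omega,I}k\|_{L^q}\leq C+C\eta\|\partial k\|_{L^q},\qquad
\|\dv k-\tfrac12d\tr k\|_{L^q}\leq C+C\eta\|\partial k\|_{L^q}.
\end{equation}
The second holds because $\dv g-\frac12d\tr g=O(\eta|\partial g|)$ in harmonic coordinates.

The operators on the left of \eqref{eq:system} have a jointly injective symbol. Indeed, suppose that it annihilates $b$ at some $\xi\neq0$. Then $\int_{S\cap\xi^\perp}b(v,v)^2\,dv=0$, so $b=\xi\otimes\zeta+\zeta\otimes\xi$ for a vector $\zeta$. The symbol of the second operator gives $0=b\xi-\frac12(\tr b)\xi=|\xi|^2\zeta$, so $b=0$.

The joint symbol thus has a left inverse which is smooth for $\xi\neq0$ and homogeneous of degree $-1$. Mikhlin's theorem and \eqref{eq:system} give $\|\partial k\|_{L^q}\leq C+C\eta\|\partial k\|_{L^q}$. The left-hand side is finite, and the proposition follows for small $\eta$.
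\end{proof}

We can now prove Theorems~\ref{thm:main} and~\ref{thm:alln} together.

\begin{theorem}
For each $n\geq2$ there is $\epsilon(n)>0$, and for all $n<q<\infty$ and $Q>0$ there is $r_0=r_0(n,q,Q)>0$, such that the following holds. Let $(M^n,p)$ be $L$-controlled, and suppose that $n=3$ or that \eqref{eq:reif} holds. Then there is a harmonic chart of radius $r=r_0L$ at $p$ with
\[
\sup_{D_r}|g-\delta|+r^{1-n/q}\|\partial g\|_{L^q(D_r)}\leq Q .
\]
\end{theorem}

\begin{proof}
By scaling we may take $L=1$. We claim that $r_h(p)$ has a positive lower bound depending only on $n$, if $\epsilon(n)$ is small enough. Otherwise there are $1$-controlled manifolds $(M_i,p_i)$ with $r_h(p_i)\to0$ which, if $n\neq3$, satisfy \eqref{eq:reif} with constants $\epsilon_i\to0$.

Put $e(x)=\frac12-d(p_i,x)$ on $B_{1/2}(p_i)$. The infimum $m_i$ of $r_h/e$ over this ball is positive and tends to zero. Choose $x_i$ with $r_h(x_i)<2m_ie(x_i)$. On the ball of radius $e(x_i)/2$ about $x_i$ we then have $r_h>r_h(x_i)/4$. Rescale $M_i$ so that
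\[
r_h(x_i)=4 .
\]
The radius of this ball becomes some $L_i>1/m_i$. Thus $(M_i,x_i)$ is $L_i$-controlled, $L_i\to\infty$, and $r_h>1$ on $B_{L_i}(x_i)$.

Restrict the harmonic charts at the points of $B_{L_i/2}(x_i)$ to a small fixed radius, and rescale them to radius $10$. Then Proposition~\ref{prop:reg} applies with $q=4n$. By Morrey's inequality, the metrics are uniformly bounded in $C^{3/4}$ in charts of a fixed radius. By Theorem~\ref{thm:CG}, a subsequence of $(M_i,x_i)$ converges in the pointed $C^{2/3}$ topology. The limit is isometric to $\R^n$. For $n=3$ this is Proposition~\ref{prop:limit}, and otherwise it follows from $\epsilon_i\to0$.

The isometry is of class $C^{1,2/3}$. So we may regard the $g_i$ as metrics on $D_{20}$ which converge to $\delta$ in $C^{2/3}$, with $x_i\to0$. Let $y_i:\overline D_{10}\to\R^n$ be the map with $g_i$-harmonic components which is the identity on the boundary. By \cite[Theorems 8.16, 8.33 and 8.34]{GT}, $y_i$ converges to the identity in $C^{1,2/3}(\overline D_{10})$. After affine changes which tend to the identity, the maps $y_i$ define harmonic charts of radius $5$ at $x_i$ in which $[g_i]_{C^{2/3}}\to0$. This contradicts $r_h(x_i)=4$, and the claim is proved.

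Now apply Proposition~\ref{prop:reg} with exponent $2q$ to the chart at $p$ given by the claim, again after restricting and rescaling. We find $r_1>0$ and $C$, depending only on $n$ and $q$, with $\|\partial g\|_{L^{2q}(D_{r_1})}\leq C$. For $r\leq r_1$ the inequalities of H\"older and Morrey give
\[
\sup_{D_r}|g-\delta|+r^{1-n/q}\|\partial g\|_{L^q(D_r)}\leq Cr^{1-n/(2q)}.
\]
The right-hand side is at most $Q$ for a suitable $r=r_0(n,q,Q)$.
\end{proof}

\section{Applications}\label{sec:app}

\noindent We begin with compactness and stability.

\begin{proof}[Proof of Corollaries~\ref{cor:compact} and~\ref{cor:stable}]
A manifold in $\mathcal S(\lambda,i_0,d)$ is $L$-controlled at each of its points, with $L=\min(i_0,\lambda^{-1/2})$. Given $\alpha<1$, choose $q$ with $1-3/q>\alpha$. Theorem~\ref{thm:main}, Morrey's inequality and Theorem~\ref{thm:CG} show that every sequence in the class has a $C^\alpha$ convergent subsequence. The limit is closed because of the diameter bound. Along such a subsequence the volumes converge and the diffeomorphism type is eventually constant. This proves Corollary~\ref{cor:compact}.

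Suppose that Corollary~\ref{cor:stable} fails for pairs $M_i,N_i$ with $d_{GH}(M_i,N_i)\to0$. We may assume that both sequences converge in $C^\alpha$. Their limits are isometric as metric spaces, hence by a $C^1$ diffeomorphism. Composing it with the diffeomorphisms which realize the convergence gives $C^1$ diffeomorphisms $M_i\to N_i$ whose bi-Lipschitz constants tend to one. These can be approximated by smooth diffeomorphisms, a contradiction.
\end{proof}

Without the diameter bound, the same argument gives precompactness in the pointed $C^\alpha$ topology for complete three-manifolds.

To pass from the injectivity radius to the conjugate radius we lift the metric to the tangent spaces, as is done for Ricci curvature in \cite{PWY}.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
For $p\in M$ let $N$ be the open ball of radius $i_0$ in $T_pM$, with the metric $\exp_p^*g$. We claim that $\inj_N(x)\geq i_0/4$ if $|x|<i_0/4$.

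The exponential map $\exp_x$ of $N$ is defined, and is a local diffeomorphism, on the ball of radius $3i_0/4$. Let $\xi\in T_xN$ be the vector of length $|x|$ which corresponds to the radial segment from $x$ to $0$. Lift the radial geodesics of $B_{i_0/2}(0)$ through $\exp_x$, starting at $\xi$. By the Gauss lemma the lifts stay in the ball of radius $|x|+i_0/2$. They define a smooth right inverse $\Phi:B_{i_0/2}(0)\to T_xN$ of $\exp_x$ with $\Phi(x)=0$. For $|\zeta|<i_0/4$, uniqueness of lifts gives $\Phi(\exp_x\zeta)=\zeta$. This proves the claim.

So Theorem~\ref{thm:main} applies to $(N,0)$. After rescaling $M$ by a factor depending only on $\lambda$ and $i_0$, we have $r_h(0)>1$ in $N$. Composing the charts with $\exp_p$, we obtain for every $p\in M$ and $r\leq1$ a local diffeomorphism $D_r\to M$ whose image contains $B_{r/2}(p)$. For the pulled back metric the coordinates are harmonic, and $|g-\delta|+r^{2/3}[g]_{C^{2/3}}\leq r^{2/3}/50$. In the terminology of Petersen, Wei and Ye, the weak harmonic $C^{0,2/3}$ norm of $M$ on each scale $r\leq1$ is at most $r^{2/3}$. By \cite[Theorem 1.1]{PWY}, a complete manifold with such a bound carries, for each $\eta>0$, a metric between $e^{-\eta}g$ and $e^\eta g$ whose sectional curvature is bounded in terms of $\eta$ and the dimension. Scaling back gives the first assertion. The second follows from Gromov's theorem on almost flat manifolds; see \cite[Theorem 1.4]{PWY}.
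\end{proof}

For a manifold with no conjugate points at all, Theorem~\ref{thm:flat} follows by letting $L\to\infty$ in Theorem~\ref{thm:main} on the universal cover. For the one-point statement we replace Lemma~\ref{lem:level} by the positive mass theorem with arbitrary ends \cite{LUY}. It says that an asymptotically Schwarzschild end of a complete three-manifold with $\scal\geq0$ has nonnegative mass, whatever the other ends are.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
After passing to the universal cover, $\exp_p$ is a diffeomorphism. Let $G_R$ be Green's function of the closed ball of radius $R$ about $p$, with constant term $a_R$. For $R'<R$, the difference $G_R-G_{R'}$ extends to a nonnegative harmonic function on $B_{R'}(p)$ with value $a_R-a_{R'}$ at $p$. Lemma~\ref{lem:thomson} gives $a_R\leq0$. By the Harnack inequality, $G_R$ therefore increases to a positive Green's function $G$ on $M$ with constant term $a=\lim a_R\leq0$.

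For $\epsilon>0$ the metric $(G+\epsilon)^4g$ on $M\setminus\{p\}$ is complete and has scalar curvature $(G+\epsilon)^{-4}\scal_g\geq0$. In inverted normal coordinates, its end at $p$ is asymptotically Schwarzschild with mass $2(a+\epsilon)$. So $a+\epsilon\geq0$ for all $\epsilon>0$, and hence $a=0$.

Both integrals in Lemma~\ref{lem:thomson} now tend to zero as $R\to\infty$. It follows that $\nabla G=-\nabla r/J$ and $A^TA=J\cdot I$ everywhere. By the first equation $G$, and then $J$, depends only on $r$. By the second, $g=dr^2+f(r)^2g_{S^2}$ with $f^2=J$. For such a metric
\[
\big(f(1-f'^2)\big)'=\tfrac12f^2f'\scal .
\]
On a maximal interval where $f'>1$, the function $f(1-f'^2)$ would start at zero, be nondecreasing and be negative. So $f'\leq1$, and $f\leq r$. On the other hand, Lemma~\ref{lem:jacobi} says that $\int_0^R(f^{-2}-r^{-2})\,dr\leq1/R$ for all $R$. Hence $f=r$, and $M$ is flat.
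\end{proof}

In view of Theorem~\ref{thm:alln}, we expect the restriction to dimension three to be unnecessary.

\begin{conjec}
Theorem~\ref{thm:main} and Corollary~\ref{cor:compact} hold in all dimensions.
\end{conjec}

By Section~\ref{sec:proof}, it would suffice to extend Proposition~\ref{prop:limit}. Its proof uses $n=3$ in the Gauss--Bonnet theorem, and also in the fact that the power $J^{-2/(n-1)}$ controlled by Lemma~\ref{lem:jacobi} is then the power $J^{-1}$ which appears in the energy of the radial flow.

\end{document}
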